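\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\co}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\qa}{C_{\mathrm{qa}}}
\newcommand{\qc}{C_{\mathrm{qc}}}
\newcommand{\cs}{\mbox{\upshape C}\ensuremath{{}^*}}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}

\title{Tsirelson's Problem for a Small Bell Experiment}
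\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The tensor product and commuting operator models of a Bell experiment are known to predict different correlations, but the known examples involve an enormous number of measurements. Using the rigidity of a projection with scalar partial trace, I prove that the models already differ when the two parties have eight and seven measurements, each with two outcomes. For this one fixed experiment, no algorithm can approximate the maximal tensor product value of a given Bell expression.
\end{abstract}

\maketitle

\section{Introduction}
There are two standard descriptions of a Bell experiment in quantum theory. In one, the two parties measure on different factors of a tensor product. In the other, they share a Hilbert space and their operators are only required to commute. If the parties choose among $m$ and $n$ measurements with two outcomes each, then these descriptions give compact convex sets of correlations,
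\[
\qa(m,n)\subseteq\qc(m,n)\subset\R^{m+n+mn}.
\]
Tsirelson's problem \cite{tsi} asks whether such sets are equal. Posed for all experiments at once, it is equivalent to Connes' embedding problem \cite{fri,jun,oza}.

Ji, Natarajan, Vidick, Wright, and Yuen \cite{ji} showed that the answer is no. They reduced the halting problem to approximating the tensor product value of a game, which would be impossible if the two models agreed. However, their games simulate Turing machines. The experiments are huge, and they grow with the machine. This leaves two questions open. Do the models differ for an experiment of modest size? And can the tensor product value be computed for each \emph{fixed} experiment?

If $m\leq2$, then the models agree, because two projections generate a nuclear \cs-algebra. To my knowledge, the first question has been open for all small $m,n\geq3$, and I know of no small example coming from the recent work on non-hyperlinear groups \cite{alt}.

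Several related phenomena have been found at bounded size. Slofstra \cite{slo} showed that the finite dimensional correlations do not form a closed set, and Dykema, Paulsen, and Prakash \cite{dpp} reduced his example to $m=n=5$. These correlations still lie in $\qa$. Fu, Miller, and Slofstra \cite{fms} found a fixed experiment for which exact membership is undecidable. That does not separate the two models, and it does not prevent the value from being approximated. Finally, a few measurements are enough to detect the failure of Connes embedding if the probabilities are supplemented with matrices of unlimited size \cite{fri,jun}. This gives up the finite list of numbers that an experiment produces.

So, the difficulty is to make a short list of real numbers control an arbitrarily complicated system of operators. The idea that I use comes from Hawkins' obstruction to quantizing the sphere \cite{haw}. He showed that if a projection in $\Mat_2(A)$ has a scalar partial trace other than $1$, then this one number determines an integer, and he remarked that it also determines a matrix subalgebra of $A$. I apply this idea twice. The first application produces a large matrix algebra. In the second, the partial trace is weighted, and requiring it to be scalar determines an arbitrary string of binary digits. These digits are then used to write down a graph inside the matrix algebra.

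The first application is not new. It is the theory of four projections with scalar sum, due to Kruglyak, Rabanovich, and Samo\u{\i}lenko \cite{krs}. Such sums were brought into Bell experiments in \cite{dpp}, and Man\v cinska, Prakash, and Schafhauser \cite{mps} used them to certify matrix algebras of any size. Certifying a further measurement from those already certified is known as post-hoc self-testing \cite{cmv}. Letting an entangled state stand in for the questions of a larger game is in the spirit of the ``introspection'' of Natarajan and Wright \cite{nw}.

In Section~\ref{Definitions}, I review the definitions. In Section~\ref{Games}, I restate the theorem of \cite{ji} in terms of graphs; this is the one deep result that is used. Section~\ref{Sphere} describes the four matrices on which the construction is based, and Section~\ref{General} contains the preliminary results. Of these, Lemmas~\ref{Digits} and \ref{Program} are what allow a single number to describe a graph.

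The main results are in Section~\ref{Obstruction}. I show that $\qa(8,7)\neq\qc(8,7)$, and that the maximum of a linear functional on $\qa(8,7)$ cannot be approximated by any algorithm.

\subsection{Notation}
A \emph{tracial algebra} is a von Neumann algebra with a faithful normal tracial state $\tau$, and $\norm{x}_2^2:=\tau(x^*x)$. An \emph{effect} is an operator with $0\leq x\leq1$. I will often use the fact that if $x,y\geq0$ and $\tau(xy)=0$, then $xy=0$.

The algebra of complex $k\times k$ matrices is $\Mat_k$, and $\Mat_k(\N)=\Mat_k\otimes\N$ has the normalized product trace. The projection onto a unit vector $\xi$ is $[\xi]$. A \emph{polytope} is a bounded (possibly empty) set given by finitely many linear equations and weak inequalities with real algebraic coefficients. All computations with such numbers are exact.

\section{Definitions of Correlations}
\label{Definitions}
\begin{definition}
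Let $a_1,\dots,a_m$ and $b_1,\dots,b_n$ be projections on a Hilbert space, such that each $a_i$ commutes with each $b_j$. Let $\psi$ be a unit vector and write $\ev{x}:=\ev{\psi,x\psi}$. The \emph{correlation} of these data is the point
\[
\bigl(\ev{a_i},\ev{b_j},\ev{a_ib_j}\bigr)\in[0,1]^{m+n+mn}.
\]
The set of all such points is $\qc(m,n)$. The subset $\qa(m,n)$ is the closure of the set of points obtained when the $a_i$ and $b_j$ act on the two factors of a finite dimensional tensor product.
\end{definition}

I need two standard facts.

First \cite{fri,jun}, a correlation is in $\qa$ if and only if it comes from a state on a minimal tensor product $\A\otimes_{\min}\B$ of unital \cs-algebras, with projections $a_i\in\A$ and $b_j\in\B$. Allowing effects in place of projections gives nothing more. The same holds for measurements with more outcomes.

Second \cite{dltw,npa}, the maximum of a rational linear functional on $\qc(m,n)$ is \emph{computable from above}. That is, an algorithm given $m$, $n$, and the functional lists rational upper bounds that converge to the maximum.

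\begin{lem}
\label{Disjoint}
If the maxima of rational linear functionals on a compact convex set $C$ are computable from above, then there is an algorithm which, given a polytope $\Lambda$, halts if and only if $\Lambda\cap C=\varnothing$.
\end{lem}
\begin{proof}
If $\Lambda$ is empty, halt. Otherwise, the sets are disjoint if and only if some rational functional has its maximum on $C$ strictly below its minimum on $\Lambda$. Search over all functionals and all of their upper bounds.
\end{proof}

\section{Games and Packings}
\label{Games}
A \emph{game} consists of finite sets of questions and answers, a probability distribution on pairs of questions, and a rule stating which pairs of answers win. The following is the main theorem of \cite{ji}, including the form of the perfect strategies constructed there.

\begin{thm}[Ji, Natarajan, Vidick, Wright, Yuen]
\label{MIP}
There is an algorithm that converts a Turing machine into a game with the following properties. If the machine halts, then there are projections $\pi_{x,a}$ in a finite dimensional tracial algebra, with $\sum_a\pi_{x,a}=1$, such that answering $(a,b)$ to the questions $(x,y)$ with probability $\tau(\pi_{x,a}\pi_{y,b})$ wins with certainty. If the machine does not halt, then no tensor product strategy wins with probability greater than $\frac12$.
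\end{thm}

It is convenient to replace the game with a graph, as in \cite{mrv}. Let $\Gamma$ be a simple graph with vertices $1,\dots,N$, and write $v\sim w$ for adjacency.

\begin{definition}
A \emph{packing} of $\Gamma$ of size $r$ is a family of projections $\pi_v$ in a tracial algebra, such that $\pi_v\pi_w=0$ for $v\sim w$ and $\sum_v\tau(\pi_v)=r$. The polytope $\Pi(\Gamma,r)\subset[0,1]^{2N+N^2}$ is defined by
\[
\ev{a_v}=\ev{b_v}=\ev{a_vb_v},\qquad \ev{a_vb_w}=0\ \text{ for } v\sim w,\qquad \sum_v\ev{a_v}=r .
\]
\end{definition}

\begin{cor}
\label{Packing}
There is an algorithm that converts a Turing machine into a graph $\Gamma$ and an integer $r$, such that:
\begin{enumerate}
\item if the machine halts, then $\Gamma$ has a finite dimensional packing of size $r$;
\item if it does not halt, then $\Pi(\Gamma,r)\cap\qa(N,N)=\varnothing$;
\item for some machine that does not halt, $\Gamma$ has a packing of size $r$.
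\end{enumerate}
\end{cor}
\begin{proof}
Let $r$ be the number of questions in the game. Call $(x,a)$ and $(y,b)$ incompatible if, in one of the two orders, these questions have positive probability and these answers lose. The vertices are the pairs $(x,a)$ that are not incompatible with themselves. Two distinct vertices are adjacent if they are incompatible or have the same question. Claim (1) follows immediately from Theorem~\ref{MIP}.

Suppose that a state on $\A\otimes_{\min}\B$ gives a point of $\Pi(\Gamma,r)$, and let $\psi$ be its GNS vector. Then $a_v\psi=b_v\psi$, and the vectors $a_v\psi$ and $a_w\psi$ are orthogonal for $v\sim w$. Let $S_x$ be the sum of the $a_v$ over the vertices with question $x$. Orthogonality gives $\norm{\psi-S_x\psi}^2=1-\ev{S_x}$, and these numbers sum to $0$, so $S_x\psi=\psi$. With $f(t):=\max(1,t)^{-1/2}$, the effects $f(S_x)a_vf(S_x)$ for question $x$ sum to at most $1$, and the remainder annihilates $\psi$. Add the remainder to any one of them, and do the same for the $b_v$. Since $f(S_x)\psi=\psi$, these measurements give the probabilities $\ev{a_vb_w}$, and so they win with certainty. This is a limit of tensor product strategies, which proves (2).

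If the machine halts, then $\Pi(\Gamma,r)$ meets $\qc(N,N)$. If the converse were true, then Lemma~\ref{Disjoint} would recognize the machines that do not halt, which is impossible. So, for some such machine, there is a point in the intersection. For this point $a_v\psi=b_v\psi$, so the state is tracial on the algebra generated by the $a_v$ (as in \cite{pss}). Its GNS representation gives the packing in (3).
\end{proof}

\section{The Quantized Sphere}
\label{Sphere}
Let $e\in\Mat_2(A)$ be a projection over a unital \cs-algebra, and let $\tr e\in A$ be the sum of its diagonal entries. Hawkins \cite[Lem.~5.2]{haw} proved that if $\tr e-1$ is a nonzero scalar, then it is the reciprocal of an integer. The model for this is the Bott projection over a matrix quantization of $S^2$. His proof compares two operators whose spectra agree except at the endpoints, and which also differ by a constant. The spectrum then contains an arithmetic progression, which can only stop at an endpoint.

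This can be restated in a form that an experiment can test. If $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices, then
\[
e+\sigma_1e\sigma_1+\sigma_2e\sigma_2+\sigma_3e\sigma_3=2\,(1\otimes\tr e).
\]
So a scalar partial trace gives four projections with scalar sum. The following explicit quadruple will be used throughout.

Let $d\geq1$ and $k:=2d$. Let $\co^k$ have the orthonormal basis $\xi_j$, $-d<j\leq d$. Define
\begin{equation}
\label{model}
\begin{aligned}
Z\xi_j&:=\tfrac jd\,\xi_j, & U\xi_j&:=\sqrt{1-(\tfrac jd)^2}\;\xi_{-j}\quad(j\neq0,d),\\
W\xi_j&:=\tfrac{1-2j}{k}\,\xi_j,\quad & V\xi_j&:=\sqrt{1-(\tfrac{1-2j}{k})^2}\;\xi_{1-j},
\end{aligned}
\end{equation}
with $U\xi_0:=-\xi_0$ and $U\xi_d:=0$. Then
\[
e_1,e_2:=\tfrac12(1+Z\pm U),\qquad e_3,e_4:=\tfrac12(1+W\pm V)
\]
are projections with sum $2+\frac1k$, and $e_1,e_3,e_4$ have rank $d$. The operators $V$ and $U$ alternately link the basis vectors along the path
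\begin{equation}
\label{path}
\xi_d,\ \xi_{1-d},\ \xi_{d-1},\ \xi_{2-d},\ \dots,\ \xi_1,\ \xi_0 .
\end{equation}
Since $Z$ has simple spectrum, the four projections generate $\Mat_k$.

The range of $e_1$ has the orthonormal basis
\[
f_i:=\sqrt{\tfrac{d+i}{2d}}\;\xi_i+\sqrt{\tfrac{d-i}{2d}}\;\xi_{-i}\quad(1\leq i<d),\qquad f_d:=\xi_d .
\]
Because $e_1e_2e_1=e_1Z^2$, this is an eigenbasis:
\begin{equation}
\label{position}
e_1e_2e_1f_i=(i/d)^2f_i .
\end{equation}
The operator $Y:=e_1e_3e_1$ is real and tridiagonal in this basis. For fixed $i$, as $d\to\infty$,
\begin{equation}
\label{momentum}
\ev{f_i,Yf_i}\to\tfrac12,\qquad \ev{f_{i+1},Yf_i}\to\tfrac14 .
\end{equation}
The eigenbases of $e_1e_2e_1$ and $Y$ are thus related much as position and momentum are. The graph will be stored in the momentum basis, and the packing in the position basis.

\section{General Results}
\label{General}
The first lemma is a case of the classification in \cite{krs}. The proof here is the spectral argument just described.

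\begin{lem}
\label{Ladder}
Let $p_1,\dots,p_4$ be projections in a tracial algebra $\M$, with
\[
p_1+p_2+p_3+p_4=2+\tfrac1k,\qquad \tau(p_1)=\tau(p_3)=\tau(p_4)=\tfrac12 .
\]
Then $\M\cong\Mat_k(\N)$ for a tracial algebra $\N$, with $p_i=e_i\otimes1$.
\end{lem}
\begin{proof}
In this proof, let $Z:=p_1+p_2-1$, $U:=p_1-p_2$, $W:=p_3+p_4-1$, and $V:=p_3-p_4$. Then $Z$ and $U$ anticommute, and $Z^2+U^2=1$. So $\sgn U$ interchanges the spectral projections of $Z$ for $X$ and $-X$, for any Borel set $X\subseteq(-1,1)$. The same is true of $\sgn V$ and $W$.

Since $W=\frac1k-Z$, the number $-1$ is not in $\Spec W$. By symmetry, $\tau(W)$ is therefore the trace of the spectral projection of $W$ at $1$. But $\tau(W)=0$, so $\sgn V$ is unitary. It conjugates $W$ to $-W$, and hence $Z$ to $\frac1d-Z$.

In particular, $\Spec Z\subseteq[\frac1d-1,1]$. If $z\in\Spec Z$ and $z<1$, then $-z\in\Spec Z$, and so $z+\frac1d\in\Spec Z$. This progression can only stop at $1$. Therefore the spectrum consists of numbers $j/d$ with $-d<j\leq d$.

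Let $F_j$ be the corresponding spectral projections. The operators $\sgn V$ and $\sgn U$ give partial isometries between consecutive $F_j$ along the path \eqref{path}. These generate a unital system of $k\times k$ matrix units, so $\tau(F_j)=\frac1k$. In terms of these matrix units, $Z,W,U,V$ are given by \eqref{model}, except that $UF_0$ is so far only known to be a self-adjoint unitary in $F_0\M F_0$. However,
\[
\tau(UF_0)=\tau(U)=\tau(p_1)-\tau(p_2)=-\tfrac1k,
\]
so $UF_0=-F_0$. Finally, let $\N$ be the commutant of the matrix units in $\M$.
\end{proof}

The next lemma is the second use of a scalar partial trace. Call positive numbers $\mu_1,\dots,\mu_d$ \emph{superdecreasing} if $\mu_j>\sum_{l>j}\mu_l$ for all $j$.

\begin{lem}
\label{Digits}
Let $q_1,\dots,q_d$ be projections in a unital \cs-algebra, and let $\beta\in\{0,1\}^d$. If the $\mu_j$ are superdecreasing and
\[
\sum_j\mu_jq_j=\sum_j\mu_j\beta_j ,
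\]
then $q_j=\beta_j$ for all $j$.
\end{lem}
\begin{proof}
Each $\norm{q_j-\beta_j}$ is $0$ or $1$. If $j$ is the first index for which it is $1$, then
$\mu_j=\norm{\sum_{l>j}\mu_l(q_l-\beta_l)}\leq\sum_{l>j}\mu_l$, which is a contradiction.
\end{proof}

Suitable weights can be obtained from the four projections themselves.

\begin{lem}
\label{Weights}
On the range of $e_1$, the operator $Y$ has simple spectrum. Let $y_1,\dots,y_d$ be its unit eigenvectors, in order of decreasing eigenvalue. For sufficiently small $t>0$, the matrix
\begin{equation}
\label{h}
h:=e_2+e_4-1+t\,(e_1-e_2-e_3+e_4)
\end{equation}
has a simple largest eigenvalue $\lambda$, and if $\chi$ is a unit eigenvector for it, then the numbers $\mu_j:=\abs{\ev{y_j,\chi}}^2$ are superdecreasing.
\end{lem}
\begin{proof}
The quadruple $(e_4,e_2,e_1,e_3)$ satisfies the hypotheses of Lemma~\ref{Ladder}, so it is the image of $(e_1,e_2,e_3,e_4)$ under an automorphism of $\Mat_k$. This automorphism takes $e_3e_4e_3$ to $Y$, and $Z+t(U+V)$ to $h$. It is therefore enough to prove the claims for $e_3e_4e_3$ and $Z+t(U+V)$.

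Write the path \eqref{path} as $\eta_0,\dots,\eta_{k-1}$. The $j$'th eigenvector of $e_3e_4e_3=e_3W^2$ in the range of $e_3$ is a combination of $\eta_{2j-2}$ and $\eta_{2j-1}$ with nonzero coefficients. The eigenvalues $(k+1-2j)^2/k^2$ are distinct and decreasing.

The matrix $Z+t(U+V)$ is tridiagonal in the basis $\eta_s$. Its entry linking $\eta_{s-1}$ to $\eta_s$ is $t\alpha_s$, with $\alpha_s>0$. As $t\to0$, its largest eigenvalue $\lambda$ is simple and tends to $1$, and the eigenvector tends to $\eta_0$. Let $\chi_s$ be the components of this eigenvector. For $s\geq1$, the eigenvalue equation has the form
\[
t\alpha_s\chi_{s-1}=\nu_s\chi_s-t\alpha_{s+1}\chi_{s+1},
\]
where $\nu_s$ tends to a positive limit, and the last term is absent if $s=k-1$. By downward induction, $\chi_s$ is $\chi_{s-1}$ times a factor which is asymptotic to a positive multiple of $t$. Hence $\mu_j$ is asymptotic to a positive multiple of $t^{4(j-1)}$.
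\end{proof}

For a string of digits $\beta\in\{0,1\}^d$, define
\[
B:=\sum_j\beta_j[y_j],\qquad B_{il}:=\ev{f_i,Bf_l}.
\]
The next lemma shows that the entries of this projection can describe any graph. Given $\Gamma$, let $s_v:=4^v$, $\Sigma:=\{s_1,\dots,s_N\}$, and $\gamma:=\frac12(N+1)^{-2}$.

\begin{lem}
\label{Program}
There is an algorithm which, given $\Gamma$ and $d$, chooses $\beta$ so that for all fixed $i$ and $l$ the limit $M_{il}:=\lim_{d\to\infty}B_{il}$ exists, and:
\begin{enumerate}
\item $M_{ll}=\frac12$ if $l\in\Sigma$, and $M_{ll}\geq\frac12+\gamma$ otherwise;
\item for $v\neq w$, $M_{s_vs_w}=\gamma$ if $v\sim w$, and $M_{s_vs_w}=0$ otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
Define an even sequence $(c_n)_{n\in\Z}$ by
\[
c_0:=\tfrac12+\gamma,\qquad c_{\pm2s_v}:=\gamma,\qquad c_{\pm(s_v+s_w)}:=-\gamma\ \text{ for }v\sim w,
\]
with all other terms $0$. Base $4$ expansions show that the sums $s_v+s_w$ ($v\leq w$) are distinct, and that none of them is a difference $s_v-s_w$. So the numbers $M_{il}:=c_{i-l}-c_{i+l}$ have properties (1) and (2).

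Define a polynomial $\varphi$ by $\varphi(\frac{1+\cos u}2)=\sum_nc_ne^{inu}$. On $[0,1]$ we have $\abs{\varphi-\frac12}\leq\gamma(1+N+N^2)$, so $0\leq\varphi\leq1$ there.

The tridiagonal matrix with the limiting entries \eqref{momentum} is the matrix of multiplication by $\frac{1+\cos u}2$ in the sine basis of $L^2[0,\pi]$. Therefore, for any polynomial $g$,
\begin{equation}
\label{limit}
\ev{f_i,g(Y)f_l}\to\frac2\pi\int_0^\pi g\bigl(\tfrac{1+\cos u}2\bigr)\sin iu\,\sin lu\,du .
\end{equation}
For $g=\varphi$, the right side is $M_{il}$. Equation \eqref{limit} also shows that the spectral measure of $Y$ in the vector $f_i$ converges weakly to a measure on $[0,1]$ without atoms. Its largest atom must then tend to $0$; that is,
\begin{equation}
\label{atoms}
\max_j\abs{\ev{y_j,f_i}}\to0 .
\end{equation}

It remains to round $\varphi(Y)$ to a projection. Fix $L$, and consider the set of $x\in[0,1]^d$ such that
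\[
\sum_jx_j\ev{f_i,[y_j]f_l}=\ev{f_i,\varphi(Y)f_l}\qquad\text{for all } i,l\leq L .
\]
It is nonempty, because it contains the vector of eigenvalues of $\varphi(Y)$. It is cut out of the cube by at most $L^2$ real equations, so an extreme point has at most $L^2$ coordinates other than $0$ or $1$. By \eqref{atoms}, rounding those coordinates changes the left side by an amount that tends to $0$ as $d\to\infty$.

Since $L$ was arbitrary and $\abs{B_{il}},\abs{M_{il}}\leq1$, the minimum over $\beta$ of
\[
\sum_{i,l\leq d}2^{-i-l}\abs{B_{il}-M_{il}}
\]
tends to $0$. Choose the first $\beta$ that attains this minimum.
\end{proof}

An experiment only gives access to traces of products of two operators. The last two lemmas express two more complicated relations in those terms, using one auxiliary operator for each.

\begin{lem}
\label{Commute}
Let $p,q,x$ be projections in a tracial algebra. There exists an effect $R$ with
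\begin{equation}
\label{commute}
\tau\bigl(x(1-p)\bigr)=\tau\bigl(R(1-q)\bigr)=\tau\bigl((q-R)x\bigr)=\tau\bigl(R(p-x)\bigr)=0
\end{equation}
if and only if $x\leq p$ and $x$ commutes with $pqp$. In that case, $R$ can be chosen to be a projection.
\end{lem}
\begin{proof}
The first two equations say that $x\leq p$ and $R\leq q$. The other two then say that $xq=xR=pR$. So $x\,pqp=xqp=pRp$ is self-adjoint, which means that $x$ commutes with $pqp$.

Conversely, let $R$ be the range projection of $qx$. Then $R\leq q$ and $Rx=Rqx=qx$. Also $(p-x)qx=(p-x)\,pqp\,x=0$, so $(p-x)R=0$.
\end{proof}

\begin{lem}
\label{Angle}
Let $x,Q$ be projections in a tracial algebra, and let $m\in[0,1]$. For an effect $G$, define
\[
\Delta:=\tau(xQ)+m\,\tau(x)-2\sqrt m\;\tau\bigl((x+Q-1)G\bigr).
\]
For every $G$,
\[
\norm{xQx-mx}_2^2\leq4\Delta .
\]
There is a projection $G$ for which $m\Delta\leq\norm{xQx-mx}_2^2$, and for which $\Delta=0$ if $xQx=mx$.
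\end{lem}
\begin{proof}
The maximum of $\tau((x+Q-1)G)$ is the trace of the positive part $(x+Q-1)_+$, and it is attained at a spectral projection. Consider the row $X:=(x\ \ Q)$. We have
\[
XX^*=x+Q,\qquad X^*X=\begin{pmatrix}x&0\\0&Q\end{pmatrix}+\begin{pmatrix}0&xQ\\Qx&0\end{pmatrix}.
\]
These have the same spectral distribution away from $0$, using the unnormalized trace on $2\times2$ matrices. The first summand of $X^*X$ acts as a unit for the second. So the maximum is the trace of the positive part of the second summand, which is $\tau(\sqrt{xQx})$. Therefore
\[
\Delta\geq\norm{\sqrt{xQx}-\sqrt m\,x}_2^2 ,
\]
with equality for the maximizing projection. The claims now follow by functional calculus, because $m\leq(\sqrt u+\sqrt m)^2\leq4$ for $u\in[0,1]$.
\end{proof}

\section{The Obstruction}
\label{Obstruction}
Fix $\Gamma$ and $r$, and let $d\geq s_N$. Choose $\beta$ by Lemma~\ref{Program}, and find a rational $t$ as in Lemma~\ref{Weights} by search. Define
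\[
\theta:=\sum_j\mu_j\beta_j,\qquad D:=\sum_vs_v^2,\qquad
\varepsilon_d:=\sum_{v\not\sim w}\abs{(B-\tfrac12)_{s_vs_w}}^2 ,
\]
where the last sum is over ordered pairs and includes $v=w$. By Lemma~\ref{Program}, $\varepsilon_d\to0$.

Name the eight projections of the first party and the seven of the second
\[
p_1,\,p_2,\,p_3,\,Q,\,P,\,E,\,R_1,\,R_2
\qquad\text{and}\qquad
p_1',\,p_2',\,p_4',\,Q',\,P',\,G_1',\,G_2' .
\]
Here $Q$ is meant to hold the digits, $P$ is meant to hold the packing, and $E$ is meant to be $[\chi]$. Introduce the abbreviations
\[
p_4:=2+\tfrac1k-p_1-p_2-p_3,\qquad p_3':=2+\tfrac1k-p_1'-p_2'-p_4' ,
\]
and let $H'$ be the combination \eqref{h} of the $p_i'$. Finally, write
\[
\Delta_m(x,G):=\ev{xQ'}+m\ev{x}-2\sqrt m\,\ev{(x+Q-1)G'}.
\]
Every expression in the next definition is an affine function of the correlation.

\begin{definition}
The polytope $\Lambda_d\subset[0,1]^{71}$ is defined by the following conditions.
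\begin{enumerate}
\item[(a)] $\ev x=\ev{x'}=\ev{xx'}$ and $\ev{xy'}=\ev{yx'}$, for $x,y\in\{p_1,p_2,p_3,p_4,Q,P\}$.
\item[(b)] $\ev{p_1}=\ev{p_3}=\ev{p_4}=\frac12$.
\item[(c)] For $(x,q,R)=(Q,p_3,R_1)$ and for $(x,q,R)=(P,p_2,R_2)$,
\[
\ev{x(1-p_1')}=\ev{R(1-q')}=\ev{(q-R)x'}=\ev{R(p_1'-x')}=0 .
\]
\item[(d)] $\ev E=\frac1k$, $\ev{EH'}=\frac\lambda k$, and $\Delta_\theta(E,G_1)=0$.
\item[(e)] $k\ev P=r$, $kd^2\ev{Pp_2'}\leq D$, and $k\,\Delta_{1/2}(P,G_2)\leq2\varepsilon_d$.
\end{enumerate}
\end{definition}
The coefficients are algebraic, and they can be computed from $\Gamma$, $r$, and $d$.

The meaning of (e) comes from a simple computation. If $p_i=e_i\otimes1$, $Q=B\otimes1$, and $P=\sum_i[f_i]\otimes\rho_i$ for projections $\rho_i\in\N$, then
\begin{equation}
\label{three}
\begin{gathered}
k\,\tau(P)=\sum_i\tau(\rho_i),\qquad kd^2\,\tau(Pp_2)=\sum_ii^2\,\tau(\rho_i),\\
k\,\norm{PQP-\tfrac12P}_2^2=\sum_{i,l}\abs{(B-\tfrac12)_{il}}^2\,\tau(\rho_i\rho_l).
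\end{gathered}
\end{equation}

\begin{prop}
\label{Complete}
If $\Gamma$ has a packing of size $r$, then $\Lambda_d$ meets $\qc(8,7)$ for every $d\geq s_N$. If the packing is finite dimensional, then $\Lambda_d$ meets $\qa(8,7)$.
\end{prop}
\begin{proof}
Let $\pi_v\in\N$ be the packing. In $\M:=\Mat_k(\N)$, define
\[
p_i:=e_i\otimes1,\quad Q:=B\otimes1,\quad E:=[\chi]\otimes1,\quad P:=\sum_v[f_{s_v}]\otimes\pi_v .
\]
Choose projections $R_1,R_2$ by Lemma~\ref{Commute}. Choose projections $G_1,G_2$ by Lemma~\ref{Angle}, for $(x,m)=(E,\theta)$ and $(P,\frac12)$ respectively. On $L^2(\M)$, with $\psi:=1$, let the first party act by left multiplication and the second by right multiplication. Then $\ev{xy'}=\tau(xy)$.

Conditions (a), (b), and (c) are clear, and (d) holds because $EQE=\theta E$. The terms with $v\sim w$ drop out of the last sum in \eqref{three}, so that sum is at most $\varepsilon_d$. This gives (e). If $\N$ is finite dimensional, then the correlation comes from a state on $\M\otimes_{\min}\M^{\mathrm{op}}$.
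\end{proof}

\begin{prop}
\label{Sound}
If $\Lambda_d$ meets $\qa(8,7)$ for infinitely many $d$, then $\Pi(\Gamma,r)$ meets $\qa(N,N)$.
\end{prop}
\begin{proof}
Fix such a $d$. Realize a point of the intersection by projections and a state on $\A\otimes_{\min}\B$, and let $\psi$ be the GNS vector.

The first step is to find a trace. Condition (a) gives $x\psi=x'\psi$ for $x=p_1,p_2,Q,P$. The vector
\[
\zeta:=(p_3'-p_3)\psi=(p_4-p_4')\psi
\]
is a linear combination of $\psi$, $p_1\psi$, $p_2\psi$, $p_3\psi$, and $p_4'\psi$. Its inner products with these five vectors are
\[
\ev{p_3'}-\ev{p_3},\quad \ev{p_ip_3'}-\ev{p_3p_i'}\ \ (i=1,2),\quad \ev{p_3p_3'}-\ev{p_3},\quad \ev{p_4p_4'}-\ev{p_4'},
\]
which all vanish by (a). So $\zeta=0$. It follows that
\begin{equation}
\label{mirror}
x_1\cdots x_n\psi=x_n'\cdots x_1'\psi
\end{equation}
for any word in $p_1,\dots,p_4,Q,P$, and that the state is tracial on such words.

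Let $\K$ be the closed span of the vectors \eqref{mirror}, and let $\M$ be the von Neumann algebra generated on $\K$ by these six operators. Then $\M$ is a tracial algebra, $\K=L^2(\M)$, and each of the six primed operators acts on $\K$ as right multiplication by its unprimed partner. In particular, $p_4$ is a projection in $\M$.

The compressions of $E,R_1,R_2$ to $\K$ commute with these right multiplications, so they are effects $\bar E,\bar R_1,\bar R_2\in\M$. Likewise, the compressions of $G_1',G_2'$ are right multiplications by effects $\bar G_1,\bar G_2\in\M$. Since $\ev{xy'}=\ev{x\psi,y'\psi}$, we have $\ev{xy'}=\tau(\bar x\bar y)$ whenever $x\psi$ or $y'\psi$ lies in $\K$. This covers every term in (a)--(e), except for $\ev{EG_1'}$.

The second step is to identify the operators. By (b) and Lemma~\ref{Ladder}, $\M=\Mat_k(\N)$ with $p_i=e_i\otimes1$. By (c) and Lemma~\ref{Commute}, $Q$ and $P$ are subprojections of $p_1$ that commute with $p_1p_3p_1$ and $p_1p_2p_1$ respectively. The corresponding matrices have simple spectrum on the range of $e_1$, by Lemma~\ref{Weights} and eq.~\eqref{position}. Therefore
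\[
Q=\sum_j[y_j]\otimes q_j,\qquad P=\sum_i[f_i]\otimes\rho_i
\]
for projections $q_j,\rho_i\in\N$.

By (d), $\tau(\bar E\,(\lambda-h\otimes1))=0$, so $\bar E\leq[\chi]\otimes1$. The traces agree, so this is an equality. In particular,
\[
\norm{\bar E\psi}^2=\tau(\bar E)=\norm{E\psi}^2 ,
\]
so $E\psi\in\K$, and the remaining term $\ev{EG_1'}$ is $\tau(\bar E\bar G_1)$. Now (d) and Lemma~\ref{Angle} give $\bar EQ\bar E=\theta\bar E$. This says that $\sum_j\mu_jq_j=\theta$. By Lemma~\ref{Digits}, $q_j=\beta_j$, and so $Q=B\otimes1$.

We can now apply (e), Lemma~\ref{Angle}, and eq.~\eqref{three} to get
\begin{equation}
\label{bounds}
\begin{gathered}
\sum_i\tau(\rho_i)=r,\qquad \sum_ii^2\,\tau(\rho_i)\leq D,\\
\sum_{i,l}\abs{(B-\tfrac12)_{il}}^2\,\tau(\rho_i\rho_l)\leq8\varepsilon_d .
\end{gathered}
\end{equation}
All terms in these sums are nonnegative.

The third step is to check that the $\rho_i$ give a correlation in $\qa$. The element $1\otimes\rho_i$ is a polynomial in $P$ and the matrix units of $\Mat_k$, so it is a self-adjoint polynomial in $p_1,p_2,p_3,P$. Let $\tilde a_i\in\A$ be this polynomial in the first party's operators. Let $\tilde b_i\in\B$ be the reversed polynomial in the primed operators. By \eqref{mirror}, $\tilde a_i\psi=\tilde b_i\psi$, and the same then holds for any continuous function of these self-adjoint elements. With $\kappa(u):=\min(1,\max(0,u))$, the effects $a_v:=\kappa(\tilde a_{s_v})\in\A$ and $b_v:=\kappa(\tilde b_{s_v})\in\B$ satisfy
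\begin{equation}
\label{extracted}
\ev{a_v}=\ev{b_v}=\ev{a_vb_v}=\tau(\rho_{s_v}),\qquad \ev{a_vb_w}=\tau(\rho_{s_v}\rho_{s_w}).
\end{equation}
This is a point of $\qa(N,N)$.

Finally, let $d\to\infty$ through the given values. By Lemma~\ref{Program}, the last inequality in \eqref{bounds} implies that $\tau(\rho_{s_v}\rho_{s_w})\to0$ for $v\sim w$, and that $\tau(\rho_l)\to0$ for each fixed $l\notin\Sigma$. The second inequality gives $\sum_{l>L}\tau(\rho_l)\leq D/L^2$ for every $L$, uniformly in $d$. So the first equation implies that $\sum_v\tau(\rho_{s_v})\to r$. Any accumulation point of the correlations \eqref{extracted} therefore lies in $\Pi(\Gamma,r)$, and it lies in $\qa(N,N)$ because that set is compact.
\end{proof}

\begin{thm}
\label{Separate}
For all $m\geq8$ and $n\geq7$, $\qa(m,n)\neq\qc(m,n)$.
\end{thm}
\begin{proof}
Take $\Gamma$ and $r$ from Corollary~\ref{Packing}(3). By Proposition~\ref{Complete}, every $\Lambda_d$ meets $\qc(8,7)$. By Corollary~\ref{Packing}(2) and Proposition~\ref{Sound}, only finitely many of them meet $\qa(8,7)$. For larger $m$ and $n$, add projections equal to $0$.
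\end{proof}

The same construction answers the second question from the introduction.

\begin{thm}
\label{Uncomputable}
There is no algorithm which, given a rational linear functional on $\R^{71}$ and a rational $\epsilon>0$, computes the maximum of that functional on $\qa(8,7)$ to within $\epsilon$.
\end{thm}
\begin{proof}
If there were, then Lemma~\ref{Disjoint} would apply to $\qa(8,7)$. Given a Turing machine, construct $\Gamma$ and $r$ by Corollary~\ref{Packing}, and run the algorithm of Lemma~\ref{Disjoint} on all the $\Lambda_d$ in parallel.

If the machine halts, then every $\Lambda_d$ meets $\qa(8,7)$ by Proposition~\ref{Complete}, and none of these runs terminates. If the machine does not halt, then some $\Lambda_d$ is disjoint from $\qa(8,7)$ by Proposition~\ref{Sound}, and that run terminates. So we could recognize the machines that do not halt, which is impossible.
\end{proof}

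\section{Remarks}
The correlation in Theorem~\ref{Separate} was built from just eleven projections in a tracial algebra, namely $p_1,\dots,p_4,Q,P,E,R_1,R_2,G_1,G_2$. So, the failure of Connes embedding is already visible in the second moments $\tau(x_ix_j)$ of eleven projections: these moments are not a limit of the corresponding moments of matrix projections. Equivalently, the two models have different synchronous correlations with eleven questions and two answers.
\medskip

The experiment is small, but the numbers are not simple. The graph is stored in the digits of $\theta$, and the proof gives no useful bound on the distance from the correlation to $\qa(8,7)$. Some such loss is inevitable in Theorem~\ref{Uncomputable}. For any fixed accuracy, a compact convex set in $\R^{71}$ can be approximated by a single polytope. What is impossible is to produce these approximations by one algorithm for all accuracies.
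\medskip

I have not determined the smallest experiment for which the models differ. The cases with $\min(m,n)\geq3$ that are not covered by Theorem~\ref{Separate} or its mirror image remain undecided here, including $m=n=3$. Of the fifteen measurements, six certify the matrix algebra, five certify the digits, and four test the packing. It is plausible that some of these tasks can share a measurement, but I do not see how this method could reach $m=n=3$, since the matrix algebra alone uses that many.

\end{document}
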